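# On the Stokes constants and the modularity of the 3D-index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garoufalidis, Gu and Mariño conjectured that the coefficients of the 3D-index of a cusped hyperbolic 3-manifold are the Stokes constants of the perturbative Chern–Simons series at the hyperbolic structure. Garoufalidis and Wheeler conjectured that the index grows exponentially, at a rate given by the volume, as $q\to1$ through non-real values. We prove both statements for every manifold glued from regular ideal tetrahedra. The second is proved in a stronger, modular form, in which the index reappears as a factor of its own asymptotic expansion. We also obtain the growth for long Dehn fillings of these manifolds along even slopes, including closed ones, and a formula of Hardy–Ramanujan type for the coefficients.

## 1. Introduction

The 3D-index of Dimofte, Gaiotto and Gukov [DGG] assigns $q$-series with integer coefficients to a cusped hyperbolic 3-manifold. Hodgson, Kricker and Siejakowski [HKS] studied its meromorphic version [GK1] as $q\to1$ along the real axis. Their heuristic analysis finds the hyperbolic volume there as one frequency of oscillation among several.

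Two later conjectures single out the hyperbolic structure. According to Garoufalidis and Wheeler [GW], it dominates all other contributions once $q$ leaves the real axis. According to Garoufalidis, Gu and Mariño [GGM], its divergent perturbative series contains the index itself, as a sequence of Stokes constants. In this paper we prove these two statements for an infinite class of manifolds. We do not prove them for all hyperbolic manifolds.

### 1.1. The manifolds and the series

An orientable cusped hyperbolic 3-manifold is *tetrahedral* if it is glued from regular ideal tetrahedra [FGGTV]. All finite covers of the figure-eight knot complement are tetrahedral. Since that knot is universal [HLM], every closed orientable 3-manifold contains a link with tetrahedral complement.

Throughout, $M$ is tetrahedral, with $r$ cusps, $N$ tetrahedra and volume $V=Nv_3$. We write
$$q=e^{2\pi i\tau},\qquad X=-1/\tau,\qquad \tilde q=e^{2\pi iX}.$$
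Our $q$ is the square of the parameter used in [HKS].

Let $K=\ker\bigl(H_1(\partial M;\mathbb Z)\to H_1(M;\mathbb F_2)\bigr)$, and let $I(\omega)$ be the total 3D-index at $\omega\in K$. For a subgroup $\Lambda\subset K$ we set
$$\mathcal I_\Lambda(\tau)=\sum_{\omega\in\Lambda}I(\omega)\in\mathbb Z[[q^{1/2}]].$$
There are three main cases.

- $\Lambda=0$ gives the usual $q$-series index.
- $\Lambda=K$ gives the meromorphic 3D-index at trivial peripheral holonomy.
- Choose a primitive curve $\mu_i$ on each cusp and put $\Lambda_\mu=K\cap\operatorname{span}(\mu_1,\dots,\mu_r)$. This gives the *rotated* index, which is the one considered in [GGM].

### 1.2. Stokes constants

Let $Z(X)$ be the state integral of $(M,\mu)$, normalised as in Section 4.1. Let $\Phi(X)=\sum\varphi_kX^{-k}$ be its formal expansion at the complete structure. Up to an elementary factor, this is the series of Dimofte and Garoufalidis [DG].

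**Theorem 1.1.** *Write $\mathcal I_{\Lambda_\mu}=\sum_{k\ge0}a_kq^{k/2}$. The Borel transform $B(\zeta)=\sum\varphi_k\zeta^k/k!$ converges near $0$ and has the following properties.*

1. *For some $\delta>0$, it extends holomorphically to the half-plane $\operatorname{Re}\zeta>-\delta$, cut along the segments $\pi ik+(-\delta,0]$ with $k\in\mathbb Z\setminus\{0\}$.*
2. *The state integral is the Borel sum: $Z(X)=X\int_0^\infty e^{-X\zeta}B(\zeta)\,d\zeta$ for $\operatorname{Re}X>1$.*
3. *For every $k\ge1$ and small $w$,*
$$B(\pm\pi ik+w)=\pm\frac{a_k}{2\pi i}\,B(w)\log w+(\text{holomorphic}).$$

Part (3) is the identity between Stokes constants and the 3D-index conjectured in [GGM]. In particular, the formal series $\Phi$ determines the rotated index.

### 1.3. Modularity

Put $\Lambda^\vee=\{\omega\in K\cap\mathbb R\Lambda:\ \omega\cdot\Lambda\subset4\mathbb Z\}$, where the dot is the intersection pairing. The groups $0$ and $\Lambda_\mu$ are self-dual, while $K^\vee=2K$.

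**Theorem 1.2.** *Let $\Lambda\subset K$ have rank $d$. There are constants $c_0>0,c_1,c_2,\dots$ such that for all $n\ge1$ and all $y,\varepsilon>0$,*
$$\mathcal I_\Lambda(-1/X)=X^{(d-r)/2}e^{VX/\pi}\Bigl(\mathcal I_{\Lambda^\vee}(X)\sum_{k<n}c_kX^{-k}+O(X^{-n})\Bigr)$$
*uniformly as $X\to\infty$ with $\operatorname{Im}X\ge y$ and $\operatorname{Re}X\ge\varepsilon|X|$. Here $c_0=3^{(d-r)/4}D_\Lambda^{-1/2}$, where $D_\Lambda$ is the Gram determinant defined in Section 2.2.*

Along a ray, $\mathcal I_{\Lambda^\vee}(X)$ tends to $1$ exponentially fast, and we obtain the growth predicted in [GW]. Along a horizontal line this factor is periodic and survives. The theorem is then a quantum modularity statement in the sense of [Z, GZ].

### 1.4. Dehn fillings and the size of the coefficients

Let $s$ be a slope on a cusp, with dual slope $s^*$. Gang and Yonekura [GY] attach to the filling along $s$ the series
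$$\tfrac12\sum_{k\in\mathbb Z}(-1)^k\Bigl((q^{k/2}+q^{-k/2})\,I(ks)-I(ks+2s^*)-I(ks-2s^*)\Bigr);\tag{1.1}$$
see also [CHR]. When $h$ cusps are filled, we apply (1.1) to each of them, take the zero class on the other cusps, and call the result $\mathcal I_{M(s)}$. A slope is *even* if it lies in $K$.

**Theorem 1.3.** *Let $\varepsilon>0$. If $s_1,\dots,s_h$ are sufficiently long even slopes on distinct cusps, then there is $c>0$ such that*
$$\mathcal I_{M(s)}(-1/X)=X^{(h-r)/2}e^{\operatorname{Vol}(M(s))X/\pi}\bigl(c+O(X^{-1})\bigr)$$
*as $X\to\infty$ with $\varepsilon\le\arg X\le\frac\pi2-\varepsilon$.*

Every one-cusped manifold has infinitely many even slopes, so this covers infinitely many closed manifolds.

**Corollary 1.4.** *Let $\sum a_nq^n$ be a series from Theorem 1.2, or from Theorem 1.3 with sufficiently long slopes, which involves only integral powers of $q$. Write its leading term along rays as $cX^\beta e^{WX/\pi}$, so that $W$ is the volume. Then*
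$$a_n=\frac{2\pi c}{\sqrt W}\Bigl(\frac{2\pi^2n}{W}\Bigr)^{\frac{2\beta-3}4}e^{2\sqrt{Wn}}\Bigl(\cos\bigl(2\sqrt{Wn}+\tfrac{(2\beta+1)\pi}8\bigr)+O(n^{-1/2})\Bigr).$$

### 1.5. Example: the figure-eight knot complement

Here $\mathcal I_0=1-2q-3q^2+\cdots$ and $D_0=6$. Corollary 1.4 gives
$$a_n\approx\frac{\sqrt V}{3^{1/4}\sqrt6\,\pi n}\,e^{2\sqrt{Vn}}\cos\bigl(2\sqrt{Vn}\bigr).$$
For $n=8,9,10$ the right-hand side equals $-11.4$, $-51.6$ and $-105.5$. The true coefficients, listed in [GHHR], are $-12$, $-52$ and $-106$.

For $\Lambda=K$ we find $D_K=9/2$ and $c_0=2^{1/2}3^{-3/4}$, which is the geometric term predicted in [HKS]. For $\Lambda=2H_1(\partial M;\mathbb Z)$ we find $c_0=2^{-1/2}3^{-3/4}$, which is the constant obtained numerically in [GW].

### 1.6. Earlier work

The closest rigorous result known to us is that of Fantini and Wheeler [FW], who proved that the state integrals of the knots $4_1$ and $5_2$ are Borel sums. The role of the $\tilde q$-factor of Faddeev's function in producing Stokes constants was recognised in [GGM] and [FW].

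The use of a polyhedron of maximal volume to control a state sum is familiar from the Chen–Yang conjecture. There the polyhedron is the regular octahedron [BDKY], and fillings of the resulting manifolds were treated recently in [Sh, MWYY]. We do not address the part of [GW] which concerns Turaev–Viro invariants.

Our proofs rest on two observations. First, the extremality of the regular tetrahedron, combined with the minimum principle, controls the state integral in *every* direction of the cut plane. Second, in the tangential directions the integrand has an infinite lattice of nearly equal peaks. The stationary peaks are indexed by normal surfaces, and their weights add up to the 3D-index at $\tilde q$.

## 2. Preliminaries on the 3D-index

We write $q^a=e^{2\pi ia\tau}$. The letters $c,C,\delta$ denote positive constants which may change from line to line.

### 2.1. The tetrahedral index

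The tetrahedral index is defined by
$$K_m(\zeta;q)=\frac{(q^{1-m/2}\zeta^{-1};q)_\infty}{(q^{-m/2}\zeta;q)_\infty}=\sum_{e\in\mathbb Z}I_\Delta(m,e)\,\zeta^e,\qquad0<|\zeta|<1.$$
The function $J_\Delta(a,b,c)=(-q^{1/2})^{-b}I_\Delta(b-c,a-b)$ is symmetric in $a,b,c$ [GHHR, §2]. Put $\nu=e^{\pi i(\tau+1)/3}$, so that $\nu^3=-q^{1/2}$. For $\gamma=(m,e)=(b-c,a-b)$ define
$$\hat J(\gamma;\tau)=\nu^{a+b+c}J_\Delta(a,b,c)=\nu^{e-m}I_\Delta(m,e).$$
Then
$$\hat J(m,e;\tau)=\nu^{-m}\int_0^1K_m(\nu e^{2\pi i\theta};q)\,e^{-2\pi ie\theta}\,d\theta.\tag{2.1}$$

Exchanging $b$ and $c$ gives
$$\hat J(m,e)=\hat J(-m,m+e).\tag{2.2}$$
Consequently the integrand of (2.1), including the factor $\nu^{-m}$, has modulus $|q|^{|m|/6}|K_{-|m|}(\nu e^{2\pi i\theta})|$.

By symmetry, any of $m$, $e$, $m+e$ can play the role of $\pm m$. Writing $\|\gamma\|=\max(|m|,|e|,|m+e|)$, we obtain
$$|\hat J(\gamma;\tau)|\le|q|^{\|\gamma\|/6}\,\kappa(q),\qquad \kappa(q)=\sup_{m\le0,\ |w|=1}|K_m(\nu w;q)|.\tag{2.3}$$
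Expanding the logarithm of $K_m$ gives
$$\log\kappa(q)\le2\sum_{n\ge1}\frac{|q|^{n/6}}{n|1-q^n|}.\tag{2.4}$$
In particular, $\kappa(q)$ is bounded when $\operatorname{Im}\tau$ is bounded away from zero.

### 2.2. Normal classes

Let $\mathcal N$ be the group of integer solutions of the $Q$-matching equations, modulo tetrahedral solutions. The coordinates $(m_j,e_j)$ embed $\mathcal N$ as a saturated sublattice of $\mathbb Z^{2N}$. We use the following facts from [N] and [GHHR].

- **(N1)** The boundary map $\partial:\mathcal N\to K$ is onto, with kernel of rank $N-r$. The space $\mathbb R\mathcal N$ is spanned by the coefficient vectors of the edge equations and of the peripheral gluing equations. The former have zero boundary, and the vector of a curve $\mu$ has boundary $\pm2\mu$.
- **(N2)** The symplectic form $\langle\gamma,\gamma'\rangle=\sum_j(m_je_j'-e_jm_j')$ equals $\pm\frac12\,\partial\gamma\cdot\partial\gamma'$ on $\mathcal N$.
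- **(N3)** If $\alpha$ is a generalised angle structure with peripheral angle-holonomy $\rho_\alpha$, and $S$ is a normal class, then $\sum_\square\alpha(\square)S(\square)=-\pi\chi(S)+\frac12\rho_\alpha(\partial S)$.

The index $I(\omega)$ is the sum of $(-q^{1/2})^{-\chi(S)}\prod_jJ_\Delta(S_j)$ over the classes in $\mathcal N$ with boundary $\omega$. The constant angle structure $\pi/3$ has $\rho=0$, so (N3) gives
$$\mathcal I_\Lambda(\tau)=\sum_{\gamma\in\mathcal L_\Lambda}\hat J(\gamma;\tau),\qquad \mathcal L_\Lambda=\partial^{-1}\Lambda,\qquad\hat J(\gamma;\tau)=\prod_j\hat J(\gamma_j;\tau).\tag{2.5}$$
This sum converges absolutely by (2.3). We let $D_\Lambda$ be the Gram determinant of the form $\sum_j(m_j^2+m_je_j+e_j^2)$ on $\mathcal L_\Lambda$.

## 3. Asymptotic toolbox

### 3.1. Uniform estimates

**Lemma 3.1.** *Fix $y>0$. If $\operatorname{Im}X\ge y$, $|X|\ge2$ and $|z|\le|q|^{1/6}$, then*
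$$\log(z;q)_\infty=\frac{iX}{2\pi}\operatorname{Li}_2(z)+O(\log^2|X|).$$

*Proof.* We have $\log(z;q)_\infty=-\sum_nz^n/\bigl(n(1-q^n)\bigr)$, and
$$\frac1{1-q^n}=-\frac{iX}{2\pi n}+r_n,\qquad|r_n|\le C+\frac C{\operatorname{dist}(n\tau,\mathbb Z\setminus\{0\})}.$$
The first term produces the dilogarithm.

Note that $|n\tau+l|=|n-lX|/|X|\ge y/|X|$ for $l\neq0$, and that $|z|^n\le e^{-cn/|X|^2}$. Hence the terms with $n>|X|^3$ contribute $O(1)$.

Fix $l\ne0$. The integers $n$ with $|n\tau+l|\le\frac12$ are comparable to $|lX|$ and lie in an interval of length at most $|X|$. They contribute at most
$$\frac C{|l|}\sum_n\frac1{|n-lX|}\le\frac{C\log|X|}{|l|}.$$
Summing over $|l|\le2|X|^2$ gives $O(\log^2|X|)$. The bounded part of $r_n$ contributes $O(\log|X|)$. ∎

On the closed unit disc, $\operatorname{Li}_2$ has modulus of continuity $O(\delta\log\frac1\delta)$. We may therefore move $z$ by $O(1/|X|)$ in the main term without changing the error.

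For $\operatorname{Im}u\ge0$ put $L(u)=\frac i{2\pi}\operatorname{Li}_2(e^{2\pi iu})$. This function continues analytically across $(0,1)$, and $L'(u)=\log(1-e^{2\pi iu})$. At $u=\frac16$ and $u=\frac56$, with the upper and lower signs respectively,
$$L=\mp\frac{v_3}{2\pi}+\frac{\pi i}{72},\qquad L'=\mp\frac{\pi i}3,\qquad L''=\pi(\pm\sqrt3+i).\tag{3.1}$$
We also put $\ell(x)=L(\frac16+x)-L(\frac16)+\frac{\pi i}3x$, which vanishes to second order at $0$.

**Lemma 3.2.**

1. *For $|z|\le1$ we have $\pm\operatorname{Im}\operatorname{Li}_2(z)\le v_3$, with equality only at $z=e^{\pm\pi i/3}$.*
2. *For $\operatorname{Im}x>0$ we have $\operatorname{Re}\bigl(\ell(x)/x^2\bigr)>0$.*

*Proof.* On the unit circle, $\operatorname{Im}\operatorname{Li}_2(e^{i\theta})$ is odd and has derivative $-\log|2\sin(\theta/2)|$. Its unique maximum is $v_3$, attained at $\theta=\pi/3$. The maximum principle gives (1).

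The function $\ell(x)/x^2$ is continuous on the closed upper half-plane and tends to $0$ at infinity. For real $x$,
$$2\pi\operatorname{Re}\ell(x)=v_3-\operatorname{Im}\operatorname{Li}_2\bigl(e^{2\pi i(1/6+x)}\bigr)\ge0.$$
The minimum principle gives (2). ∎

### 3.2. Circle-valued angles

Let $w=(w_\square)$ be unit complex numbers attached to the quadrilateral types, with product $1$ in each tetrahedron. Then $w$ is a character of $\mathbb Z^{2N}$. With $p=q^{1/2}$, the identity of [GK1] and [HKS, Appendix A] reads
$$\mathcal G(w):=\sum_{\gamma\in\mathbb Z^{2N}}\hat J(\gamma;\tau)\,w^\gamma=\Bigl(\frac{(p;p)_\infty^2}{(p^2;p^2)_\infty}\Bigr)^N\prod_\square\frac{(-p/(\nu w_\square);p)_\infty}{(\nu w_\square;p)_\infty}.$$

Put $\theta_\square=\operatorname{Arg}(e^{\pi i/3}w_\square)$. Let $\operatorname{Vol}(\theta)$ be the sum of the values of the Lobachevsky function at these angles, and let $E(\theta)=\sum|\theta_\square|-N\pi$. Lemma 3.1 and the dilogarithm identity in [HKS, §4.1] give
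$$\log|\mathcal G(w)|=\frac{\operatorname{Re}X}\pi\operatorname{Vol}(\theta)-\frac{\operatorname{Im}X}2E(\theta)+O(\log^2|X|).\tag{3.2}$$

We have $|\operatorname{Vol}|\le V$, and $E\ge0$ by [HKS, §4.3]. The equalities $\operatorname{Vol}=V$ and $E=0$ hold together only at $w=1$. Since $\mathcal I_\Lambda$ is the average of $\mathcal G$ over the annihilator of $\mathcal L_\Lambda$, we conclude that
$$|\mathcal I_\Lambda(-1/X)|\le\exp\bigl(V|\operatorname{Re}X|/\pi+O(\log^2|X|)\bigr),\qquad\operatorname{Im}X\ge y.\tag{3.3}$$

### 3.3. Faddeev's function

A *Gevrey symbol* is a function of $X$ with an expansion $\sum a_kX^{-k}$ whose $n$th remainder is at most $C^{n+1}n!\,|X|^{-n}$. If it depends on holomorphic parameters, the bound is required locally uniformly. We use three standard facts [Sj, §§1–2].

- Products of Gevrey symbols, and quotients by symbols with $a_0\neq0$, are Gevrey symbols.
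- Laplace's method at a non-degenerate critical point of a holomorphic phase, with a Gevrey amplitude, produces a Gevrey symbol.
- A Gevrey symbol differs by $O(e^{-\delta|X|})$ from a truncated Laplace integral of its Borel transform.

For $\operatorname{Im}X>0$ define
$$F(u;X)=\frac{(e^{2\pi iu};q)_\infty}{(e^{2\pi iuX};\tilde q)_\infty}.$$
With $\mathsf b^2=X$, this is the reciprocal of Faddeev's function $\Phi_{\mathsf b}$ at $i\mathsf b\bigl(u-\frac{1+\tau}2\bigr)$. It therefore continues to $X\in\mathbb C\setminus\mathbb R_{\le0}$. By [AK, Appendix A],
$$F(u)F(1+\tau-u)=e^{\pi iP(u)},\qquad\overline{F(\bar u;\bar X)}=\frac1{F(1+\tau-u;X)},\tag{3.4}$$
where $P(u)=X\bigl(u-\frac{1+\tau}2\bigr)^2-\frac{X+X^{-1}}{12}$.

Faddeev's function is the Borel sum of its asymptotic series [GK2]. Hence, for $u$ near any point of $(0,1)$ and for $|\arg X|\le\frac{3\pi}4$,
$$F(u;X)=e^{XL(u)}\times\bigl(\text{a Gevrey symbol with leading term }e^{L'(u)/2}\bigr).\tag{3.5}$$

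For $\operatorname{Im}X>0$, the product formulas give
$$F^-(u;X):=\frac1{F(u-\tau;-X)}=\frac{(e^{2\pi iu};q)_\infty}{(\tilde qe^{-2\pi iuX};\tilde q)_\infty}.\tag{3.6}$$
This function satisfies (3.5) for $|\arg(-X)|\le\frac{3\pi}4$. Its formal series is the same as that of $F$, because $F/F^-$ tends to $1$ exponentially fast along the imaginary axis.

### 3.4. Discarding non-stationary terms

In this subsection $\operatorname{Im}X$ is fixed and $|X|\to\infty$. Let $f(t;X)$ be holomorphic for $t$ near $0\in\mathbb C^n$. We call $f$ *Gaussian* if
$$|f(t;X)|\le C|X|^C\exp\bigl(|X|(-c|\operatorname{Re}t|^2+C|\operatorname{Im}t|^2)\bigr).$$
A *box* is a set $\mathsf B=b+\lambda[-\varepsilon,\varepsilon]^n$ with $b\in\mathbb C^n$ and $\lambda=1+O(1/|X|)$. We write $\mathsf B_0=[-\varepsilon,\varepsilon]^n$.

**Lemma 3.3.** *Let $f$ be Gaussian and let $p_0>0$. For every small $\varepsilon$ there are $\eta,\delta>0$ such that the following hold whenever $|b|\le\eta$.*

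1. $\int_{\mathsf B}f=\int_{\mathsf B_0}f+O(e^{-\delta|X|})$.
2. *If $p\in\mathbb C^n$ and $|\operatorname{Re}p|\ge p_0|X|$, then*
$$\int_{\mathsf B}f(t)e^{ip\cdot(t-b)}dt=O\bigl(e^{-\delta|X|+C\varepsilon(|\operatorname{Im}p|+|p|/|X|)}\bigr),$$
*with $C$ independent of $\varepsilon$.*
3. *Suppose that $\operatorname{Re}X>0$ and that the lattice $v+X^{-1}\mathbb Z^n$ lies in the real affine span of $\mathsf B$. Let $\chi:\mathbb Z^n\to\{\pm1\}$ be a character. Then the sum of $\chi(k)f(v+k/X)$ over the points in $\mathsf B$ is $X^n\int_{\mathsf B_0}f+O(e^{-\delta|X|})$ if $\chi$ is trivial, and $O(e^{-\delta|X|})$ otherwise.*

*Proof.* Choose $\eta\ll\varepsilon'\ll\varepsilon$. Then $f$ is exponentially small wherever $|\operatorname{Im}t|\le2\varepsilon'$ and some $|\operatorname{Re}t_j|\ge\varepsilon/2$. We may therefore translate a box by at most $\varepsilon'$ in an imaginary direction and ignore the side walls. This proves (1).

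For (2), translate by $\pm i\varepsilon'$ in a coordinate in which $|\operatorname{Re}p_j|$ is largest, with the sign of $\operatorname{Re}p_j$. We gain a factor $e^{-p_0\varepsilon'|X|/\sqrt n}$ and lose only $e^{C\varepsilon'^2|X|}$.

For (3), sum over one coordinate at a time, using the variable $k=X(t-v)$. The sum is the integral of $f\,dk/(e^{2\pi ik}-1)$ around a rectangle, with an extra factor $e^{\pi ik}$ if $\chi$ is non-trivial in that coordinate. Take the half-height of the rectangle to be $\varepsilon'|X|$, and let its vertical sides pass through half-integers. These sides are negligible. On the horizontal sides the kernel is within $O(e^{-\pi\varepsilon'|X|})$ of $0$, except that it is close to $-1$ on the upper side in the trivial case. Now apply (1). ∎

## 4. The Stokes constants of the state integral

### 4.1. The state integral

By (N1) and (N2), the lattice $\mathcal L=\mathcal L_{\Lambda_\mu}$ is saturated and Lagrangian. After cyclically relabelling the quadrilaterals in some tetrahedra, it projects injectively to the coordinates $m$; cf. [DG, Appendix A]. Thus
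$$\mathcal L=\{(m,e)\in\mathbb Z^{2N}:m+e=Qm\}$$
for a rational symmetric matrix $Q$.

Put $u_0=\frac16+\frac56\tau$, and define
$$G(x)=\exp\Bigl(\frac{v_3X}{2\pi}-\frac{\pi i}2P(u_0)+\frac{\pi i}3(X+1)x\Bigr)F(u_0+x;X),$$
$$Z(X)=Z_Q(X)=\int_{\mathbb R^N}e^{\pi i\,s^\top Qs}\prod_jG(x_j)\,ds,\qquad x=iX^{-1/2}s.$$
The contour meets no poles, and $G$ decays exponentially at both of its ends. So $Z$ is holomorphic on $\mathbb C\setminus\mathbb R_{\le0}$.

A direct computation gives
$$P(u_0+x)=Xx^2-\tfrac23(X+1)x+P(u_0),\qquad P(u_0)=\frac{X+8+X^{-1}}{36}.$$
By (3.1) and (3.5), $G(x)$ is $e^{X\ell(x)}$ times a Gevrey symbol whose leading term is $1$ at $x=0$.

The phase of the integrand is therefore $\sum\ell(x_j)-\pi i\,x^\top Qx$. In terms of $z_j=e^{2\pi i(1/6+x_j)}$ and $z_j'=1/(1-z_j)$, its critical point equations are
$$Q\bigl(\log z-\tfrac{\pi i}3\bigr)+\bigl(\log z'-\tfrac{\pi i}3\bigr)=0.$$
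By (N1), these are the edge equations together with the completeness equations along the $\mu_i$. So $Z$ is the state integral of [DG], with its exponential factor at the complete structure removed.

We let $\Phi$ be the formal Gaussian expansion of $Z$ at $s=0$. Its leading term is $\det(e^{\pi i/6}\mathbf 1-iQ)^{-1/2}$, and it is a Gevrey series by Section 3.3.

Finally, (3.4) gives $\overline{G(\bar x;\bar X)}=e^{-\pi iXx^2}G(x;X)$. Hence
$$\overline{Z_Q(\bar X)}=Z_{1-Q}(X).\tag{4.1}$$
The estimates below hold for every rational symmetric $Q$, so it will suffice to prove them in the upper half-plane.

### 4.2. Bounds in the cut plane

**Lemma 4.1.** *We have $|Z(X)|\le e^{O(\log^2|X|)}$ for $|\operatorname{Im}X|\ge1$ and $|X|\ge2$. We have $|Z(X)|\le e^{O(|X|)}$ for $|\arg X|\le\frac\pi4$ and $|X|\geq 1$. On the rays $\arg X=\pm\frac\pi4$, the function $Z$ has the asymptotic expansion $\Phi$.*

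*Proof.* Let $\operatorname{Im}X\ge1$ and $x=iX^{-1/2}s$ with $s\in\mathbb R$.

Suppose first that $s\ge0$. The arguments of the two Pochhammer symbols in $F(u_0+x)$ have moduli at most $|q|^{5/6}$ and $|\tilde q|^{1/6}$. So the first symbol is estimated by Lemma 3.1, and the second is bounded above and below.

For $s\le0$, we use (3.4) to pass to $F(\frac56+\frac\tau6-x)$, to which the same remarks apply. The factor $e^{\pi iXx^2}$ which appears has modulus $1$. In both cases we obtain
$$\log|G(x)|\le\operatorname{Re}\bigl(X\ell_\pm(x)\bigr)+O(\log^2|X|)\qquad(\pm s\ge0),\tag{4.2}$$
where $\ell_+=\ell$ and $\ell_-(x)=\overline{\ell(\bar x)}$.

Now $X\ell_\pm(x)=-s^2\ell_\pm(x)/x^2$, whose real part is non-positive by Lemma 3.2(2). Since $L$ is bounded, this real part is also at most $C|X|-\frac\pi3|s|\operatorname{Re}X^{1/2}$, and $\operatorname{Re}X^{1/2}\ge c|X|^{-1/2}$. Integrating gives the first claim.

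On the ray $\arg X=\frac\pi4$, the strict inequality in Lemma 3.2(2) makes the region $\max|x_j|\ge\varepsilon$ exponentially small. Laplace's method then gives the expansion $\Phi$.

Finally, for $|\arg X|\le\frac\pi4$ and $s\ge0$, the integral representation of Faddeev's function gives $\log F(u_0+x)=O(|X|)$. The same holds for $F(\frac56+\frac\tau6-x)$ when $s\le0$. The linear term in the exponent of $G$ supplies the decay in $s$, and the second claim follows. ∎

### 4.3. The contribution of the lattice of peaks

Let $B$ be the Borel transform of $\Phi$. For small $\delta>0$ put
$$g(X)=-X\int_{-\delta}^0e^{-X\xi}B(\xi)\,d\xi.$$
This entire function has the expansion $\Phi$ as $X\to-\infty$.

**Proposition 4.2.** *As $\operatorname{Re}X\to-\infty$ along the line $\operatorname{Im}X=\pm1$,*
$$Z(X)=\mathcal I_{\Lambda_\mu}(\pm X)\,g(X)+O(e^{-\delta|X|}).$$

*Proof.* Let $\operatorname{Im}X=1$. The contour is now $x=(-X)^{-1/2}s$, which makes an angle $O(1/|X|)$ with the real axis.

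**Step 1: Locating the peaks.** For $s\ge0$,
$$\operatorname{Re}\bigl(X\ell(x)\bigr)=-\frac{|X|}{2\pi}\Bigl(v_3-\operatorname{Im}\operatorname{Li}_2\bigl(e^{2\pi i(1/6+x)}\bigr)\Bigr)-\frac\pi3s\operatorname{Re}X^{1/2}+O(1),$$
and $s\operatorname{Re}X^{1/2}\sim|x|/2$. The estimate for $s\le0$ is symmetric.

Fix small $\varepsilon$ and $\eta$. By (4.2) and Lemma 3.2(1), up to an error $O(e^{-\delta|X|})$ we may restrict the integral to the boxes
$$x=n+t,\qquad|\operatorname{Re}t_j|\le\varepsilon,\qquad n\in\mathbb Z^N,\quad|n|\le\eta|X|.$$
In the variable $t$, the centre of such a box is $O(\eta)$. On the box we have
$$\operatorname{Im}\bigl(X(t+n/2)\bigr)=\tfrac12\operatorname{Re}t+O(1/|X|).\tag{4.3}$$

**Step 2: Expanding one peak.** Let $G^-$ be defined like $G$, with $F^-$ in place of $F$. Put $\tilde\nu=e^{\pi i(X+1)/3}$, and note that $e^{2\pi iXu_0}=\tilde\nu$. For $n\in\mathbb Z$, the product formula for $F$ and (3.6) give
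$$G(n+t)=G^-(t)\,\tilde\nu^{\,n}K_{-n}\bigl(\tilde\nu e^{2\pi iX(t+n/2)};\tilde q\bigr)=G^-(t)\sum_{e\in\mathbb Z}\hat J(-n,e;X)\,e^{2\pi iXe(t+n/2)}.$$
The Laurent expansion is valid on the box by (4.3). Moreover,
$$e^{-\pi iX\,x^\top Qx}=e^{-\pi iX\,t^\top Qt}\,e^{-2\pi iX\,(Qn)\cdot(t+n/2)}.$$
So the box with label $n\in\mathbb Z^N$ contributes
$$\sum_{e\in\mathbb Z^N}\hat J(-n,e;X)\int f(t)\,e^{2\pi iX(e-Qn)\cdot(t+n/2)}\,dt,\qquad f(t)=(-X)^{N/2}e^{-\pi iX\,t^\top Qt}\prod_jG^-(t_j).$$
The function $f$ is Gaussian, because $\operatorname{Re}\ell''(0)>0$.

**Step 3: Keeping the stationary terms.** Since $Q$ is rational, $|e-Qn|$ is bounded below whenever it is non-zero. By Lemma 3.3(2) and (4.3), each such integral is $O(e^{-\delta|X|+C\varepsilon|e-Qn|})$. By (2.3), $|\hat J(-n,e;X)|\le Ce^{-c(|n|+|e|)}$. For small $\varepsilon$, all these terms together are therefore $O(e^{-\delta|X|})$.

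If $e=Qn$, then Lemma 3.3(1) replaces the integral by $\int_{\mathsf B_0}f$. In the variable $s$, this last integral has the same formal integrand as the one defining $\Phi$. It is a Gevrey symbol, so it equals $g(X)+O(e^{-\delta|X|})$.

Restoring the terms with $|n|>\eta|X|$ costs another exponentially small error. We are left with $g(X)$ times
$$\sum_{n\in\mathbb Z^N,\ Qn\in\mathbb Z^N}\hat J(-n,Qn;X).\tag{4.4}$$

**Step 4: Identifying the sum.** By (2.2), $\hat J(-n,Qn)=\hat J(n,Qn-n)$, and the vectors $(n,Qn-n)$ run through $\mathcal L$. So (4.4) equals $\mathcal I_{\Lambda_\mu}(X)$ by (2.5).

For the matrix $1-Q$, the sum (4.4) runs over the vectors $(-n,n-Qn)$, which again form $\mathcal L$. Equation (4.1) now gives the statement for $\operatorname{Im}X=-1$. ∎

### 4.4. Proof of Theorem 1.1

Let $\Gamma$ be the positively oriented boundary of the half-strip $\{\operatorname{Re}X\le1,\ |\operatorname{Im}X|\le1\}$. By Proposition 4.2, $Z$ is bounded on $\Gamma$. By Lemma 4.1, it is bounded on the rays $\arg X=\pm\frac\pi4$. These rays cut the exterior of the half-strip into three regions. The growth bounds of Lemma 4.1 and the Phragmén–Lindelöf principle show that $Z$ is bounded on all three.

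For $\operatorname{Re}\zeta>0$ define the holomorphic function
$$\tilde B(\zeta)=\frac1{2\pi i}\int_\Gamma Z(X)\,e^{\zeta X}\,\frac{dX}X.$$
Cauchy's formula for $Z(X)/X$ and Fubini's theorem give
$$Z(X)=X\int_0^\infty e^{-X\zeta}\tilde B(\zeta)\,d\zeta,\qquad\operatorname{Re}X>1.\tag{4.5}$$

Now insert Proposition 4.2 along the two rays $\pm i+\mathbb R_{\le0}$. The error terms and the compact part of $\Gamma$ contribute a function which is holomorphic for $\operatorname{Re}\zeta>-\delta$. The main terms can be integrated explicitly, and contribute
$$\sum_{k\ge0}\frac{a_k}{2\pi i}\int_{-\delta}^0B(\xi)\Bigl(\frac{e^{i(\zeta+\pi ik-\xi)}}{\zeta+\pi ik-\xi}-\frac{e^{-i(\zeta-\pi ik-\xi)}}{\zeta-\pi ik-\xi}\Bigr)d\xi.$$

The $k$th term contains a factor $e^{-\pi k}$, so the series converges locally uniformly away from the cuts. The term $k=0$ is entire. For $k\ge1$, the two Cauchy integrals are singular only on the segments $\mp\pi ik+[-\delta,0]$. At the point $\mp\pi ik+w$, their singular parts are $\mp\frac{a_k}{2\pi i}B(w)\log w$.

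In particular, $\tilde B$ is holomorphic at $0$. Apply Watson's lemma to (4.5) on the ray $\arg X=\frac\pi4$ and compare with Lemma 4.1. This shows that $\tilde B=B$ near $0$, which proves all three parts. ∎

## 5. Modularity of the 3D-index

In this section $\operatorname{Im}X=y$ is fixed and $\operatorname{Re}X\to+\infty$, until the last step of Section 5.2.

### 5.1. A single tetrahedron

**Proposition 5.1.** *There is a function $\Psi(\xi;X)$, holomorphic for $\xi$ near $0\in\mathbb C^2$, of the form $X^{-1/2}e^{Xw(\xi)}a(\xi;X)$. Here $a$ is a Gevrey symbol with leading term $3^{-1/4}$ at $\xi=0$, and*
$$w(\xi)=\frac{v_3}\pi-\frac\pi{\sqrt3}(\xi_1^2+\xi_1\xi_2+\xi_2^2)+O(|\xi|^3).$$
*For every small $\varepsilon$ there are $c,\delta>0$ such that, uniformly in $\gamma\in\mathbb Z^2$,*
$$\hat J(\gamma;\tau)=(-1)^{\langle\gamma,\tilde\gamma\rangle}\hat J(\tilde\gamma;X-2)\,\Psi(\gamma/X-\tilde\gamma;X)+O\bigl(e^{(v_3/\pi-\delta)\operatorname{Re}X}|q|^{c\|\gamma\|}\bigr).$$
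*The point $\tilde\gamma\in\mathbb Z^2$ is determined by $|\gamma/X-\tilde\gamma|\le\varepsilon$. If there is no such point, the first term is omitted.*

*Proof.* **Step 1: Locating the peaks.** By Lemma 3.1,
$$\log|K_{-|m|}(\zeta)|=\frac{\operatorname{Re}X}{2\pi}\bigl(\operatorname{Im}\operatorname{Li}_2(z)-\operatorname{Im}\operatorname{Li}_2(z')\bigr)+O(\log^2|X|),$$
where $\zeta=\nu e^{2\pi i\theta}$, $z=q^{|m|/2}\zeta$ and $z'=q^{1+|m|/2}/\zeta$.

By Lemma 3.2(1), the main term is at most $v_3\operatorname{Re}X/\pi$. It is smaller by $\delta\operatorname{Re}X$ unless $z$ and $z'$ are close to $e^{\pi i/3}$ and $e^{-\pi i/3}$. This requires $m/X$ to be close to an integer $\tilde m$, and $\theta$ to be close to $-\tilde m/2$ modulo $1$. By symmetry, $e/X$ must also be close to an integer.

Taking the geometric mean of this estimate and (2.3) proves the proposition when there is no $\tilde\gamma$. When $\tilde\gamma$ exists we have $\|\gamma\|=O(|X|^2)$, so that $|q|^{\|\gamma\|}$ is bounded below and may be ignored.

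**Step 2: Factorising the integrand.** Fix a small $\varepsilon_1$, and let $\varepsilon\ll\varepsilon_1$. Write $m/X=\tilde m+\xi_1$ and $\theta=t-\tilde m/2$. By Step 1, we may restrict (2.1) to $|t|\le\varepsilon_1$.

The arguments of the denominator and the numerator of $K_m$ are $e^{2\pi iu}$ and $e^{2\pi iu'}$, where
$$u=\tfrac16(1+\tau)+\tfrac12\xi_1+t,\qquad u'=\tfrac56(1+\tau)+\tfrac12\xi_1-t.$$
Since $e^{\pi iX\xi_1}=(-1)^m\tilde q^{-\tilde m/2}$, the definition of $F$ gives the exact identity
$$K_m(\nu e^{2\pi i\theta};q)=\frac{F(u')}{F(u)}\,K_{\tilde m}\bigl((-1)^me^{\pi i(X-1)/3}e^{2\pi iXt};\tilde q\bigr).$$
We also have $\nu^{-m}=e^{-\pi i(X-1)(\tilde m+\xi_1)/3}$. Expanding $K_{\tilde m}$ in its Laurent series, we find that the restricted integral equals
$$\sum_{\tilde e\in\mathbb Z}(-1)^{m\tilde e+e\tilde m}\,\hat J(\tilde m,\tilde e;X-2)\,\Psi(\xi_1,\,e/X-\tilde e;\,X),$$
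where
$$\Psi(\xi;X)=e^{-\pi i(X-1)\xi_1/3}\int_{-\varepsilon_1}^{\varepsilon_1}\frac{F(u')}{F(u)}\,e^{-2\pi iXt\xi_2}\,dt.$$

**Step 3: Evaluating $\Psi$.** By (3.1) and (3.5), the phase of this integral is
$$\frac{v_3}\pi-\sqrt3\,\pi t^2-2\pi it\bigl(\xi_2+\tfrac12\xi_1\bigr)-\frac{\sqrt3\,\pi}4\xi_1^2+O\bigl((|t|+|\xi_1|)^3\bigr),$$
and its amplitude has leading term $1$ at the origin. For small $\xi$, Laplace's method gives the stated form of $\Psi$.

Every $\tilde e$ except the integer nearest to $e/X$ satisfies $|\operatorname{Re}(X\tilde e-e)|\ge|X|/3$. Lemma 3.3(2) applies to these terms. The dependence on $\xi_1$ and the size of $e$ cost only a factor $e^{C\varepsilon|X|}$, which is absorbed because $\varepsilon\ll\varepsilon_1$. The sum over $\tilde e$ converges by (2.3), so these terms fall within the error. ∎

### 5.2. Proof of Theorem 1.2

Write $\mathcal L=\mathcal L_\Lambda$, which has rank $n=N-r+d$. We use $\Psi$ also for the product of the functions $\Psi$ over all tetrahedra. Errors in Steps 1–3 are $O(e^{(V/\pi-\delta)\operatorname{Re}X})$.

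**Step 1: Summing over the lattice.** The sum $\sum_\gamma|q|^{c\|\gamma\|}$ grows only polynomially in $|X|$. So (2.5) and Proposition 5.1 give
$$\mathcal I_\Lambda(\tau)\approx\sum_{\tilde\gamma\in\mathbb Z^{2N}}\hat J(\tilde\gamma;X-2)\sum_{\substack{\gamma\in\mathcal L\\ |\gamma/X-\tilde\gamma|\le\varepsilon}}(-1)^{\langle\gamma,\tilde\gamma\rangle}\,\Psi(\gamma/X-\tilde\gamma;X).$$

For small $\varepsilon$, the inner sum is empty unless $\tilde\gamma\in\mathbb R\mathcal L$. To see this, apply integral linear forms which vanish on $\mathcal L$. Such a vector $\tilde\gamma$ belongs to $\mathcal N$, and its boundary lies in $K\cap\mathbb R\Lambda$.

The function $e^{-VX/\pi}\Psi$ is Gaussian. At $\xi=\gamma/X-\tilde\gamma$ we have $|X||\operatorname{Im}\xi|^2\le C\varepsilon|\tilde\gamma|$. In view of (2.3), the terms with $|\tilde\gamma|>\eta|X|$ are therefore negligible for any fixed $\eta>0$.

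**Step 2: Keeping the stationary terms.** For each remaining $\tilde\gamma$, apply Lemma 3.3(3) in a basis of $\mathcal L$. The inner sum is negligible unless $\langle\gamma,\tilde\gamma\rangle$ is even for all $\gamma\in\mathcal L$. By (N2), this condition says that $\partial\tilde\gamma\in\Lambda^\vee$.

When the condition holds, the inner sum is $X^n\int_{\mathsf B_0}\Psi$ up to a negligible error, independently of $\tilde\gamma$. Since $\mathcal I_{\Lambda^\vee}$ has period $2$, we obtain
$$\mathcal I_\Lambda(\tau)\approx\mathcal I_{\Lambda^\vee}(X)\;X^n\!\int_{\mathsf B_0}\Psi.$$

**Step 3: The Gaussian integral.** By Laplace's method, the last factor is $X^{(d-r)/2}e^{VX/\pi}$ times a Gevrey symbol $\sum c_kX^{-k}$. Its leading term is
$$c_0=3^{-N/4}\,3^{n/4}D_\Lambda^{-1/2}=3^{(d-r)/4}D_\Lambda^{-1/2}.$$
We may replace this symbol by
$$g_\Lambda(X)=X\int_0^{\delta'}e^{-X\xi}\sum_k c_k\frac{\xi^k}{k!}\,d\xi$$
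for a small $\delta'>0$.

**Step 4: Leaving the horizontal line.** In the quadrant $\operatorname{Re}X\ge0$, $\operatorname{Im}X\ge y$, consider
$$R(X)=e^{-(V/\pi-\delta)X}\Bigl(\mathcal I_\Lambda(-1/X)-\mathcal I_{\Lambda^\vee}(X)\,X^{(d-r)/2}e^{VX/\pi}g_\Lambda(X)\Bigr).$$
We have shown that $R$ is bounded on the horizontal edge. By (3.3), it has exponential type and grows subexponentially on the vertical edge.

The Phragmén–Lindelöf principle shows that $e^{i\varepsilon'X}R(X)$ is bounded in the quadrant, for every $\varepsilon'>0$. In the region $\operatorname{Re}X\ge\varepsilon|X|$, the expression in brackets is thus exponentially smaller than $e^{VX/\pi}$. There $g_\Lambda$ has the expansion $\sum c_kX^{-k}$, and the theorem follows. ∎

## 6. Dehn fillings and the growth of the coefficients

### 6.1. Proof of Theorem 1.3

**Step 1: An integral formula.** Let $\Omega$ be the set of characters $w$ of $\mathbb Z^{2N}$ such that
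$$w^\gamma=(-1)^{k_1+\dots+k_h}\quad\text{whenever }\gamma\in\mathcal N\text{ and }\partial\gamma=\textstyle\sum k_is_i.$$
The slopes are even, so all these boundary classes occur. Thus $\Omega$ is a coset of a compact group of dimension $N+r-h$. Averaging $\mathcal G$ over $\Omega$ gives $\sum_k(-1)^{\sum k_i}I(\sum k_is_i)$.

The other terms of (1.1) are obtained by modifying the integrand in two ways.

To shift the boundary class by $\pm2s_i^*$, we multiply by $w^{\mp\gamma_i}$, where $\partial\gamma_i=2s_i^*$.

To insert $q^{\pm k_i/2}$, choose a tangential angle structure $\beta_i$ with $\rho_{\beta_i}(s_i)=2\pi$ and with zero holonomy on the other cusps. For long slopes, $\beta_i$ can be taken small. In the factor of $\mathcal G$ belonging to $\square$, we replace $\nu$ by $\nu p^{\pm\beta_i(\square)/\pi}$. By (N3), this has the required effect.

All these series converge by (2.3), and the estimate (3.2) holds for all the modified integrands.

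**Step 2: Locating the maxima.** Fix a small neighbourhood $U$ of $w=1$, independent of the slopes. In the given sector, (3.2) bounds the integrands outside $U$ by $e^{(V-\delta)\operatorname{Re}X/\pi}$. We take the slopes so long that $\operatorname{Vol}(M(s))>V-\delta$.

By (N3), the set $\Omega\cap U$ consists of the strict angle structures $\theta$ near $\pi/3$ for which
$$\rho_\theta(s_i)\in2\pi+4\pi\mathbb Z\qquad\text{for all }i.$$

Let $v(\rho_1,\dots,\rho_h)$ be the maximal volume of an angle structure with $\rho_\theta(s_i)=\rho_i$. The volume is strictly concave. Near the complete structure, its maximiser on such a slice is the hyperbolic structure with log-holonomies $i\rho_i$ along the $s_i$ which is complete at the other cusps [FG]. So $v$ is strictly concave, and it is even in each variable by [NZ].

The maximum over $\Omega\cap U$ is therefore attained exactly at the $2^h$ points with $\rho_i=\pm2\pi$. Its value is $\operatorname{Vol}(M(s))$, and each maximum is non-degenerate.

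**Step 3: The amplitudes do not cancel.** Let $\alpha=\frac\pi3+\sum\pm\beta_i$ be the angle structure used in one of the integrands. By (3.5) and the modular transformation of $(p;p)_\infty$, the expansion computed in [HKS, §5.1] is valid in our sector. On $U$ it reads
$$(2X)^{N/2}\prod_\square(\sin\theta_\square)^{\alpha(\square)/\pi-1/2}\;e^{X\operatorname{Vol}(\theta)/\pi}\bigl(1+O(X^{-1})\bigr).$$

At each maximum, the shift by $\pm\beta_i$ multiplies this amplitude by $e^{\pm l_i}$, where $l_i=-2\,\partial v/\partial\rho_i$. We have $l_i\ne0$, since $v$ is even and strictly concave in $\rho_i$. The character $w^{\gamma_i}$ takes some value $e^{i\vartheta_i}$ there.

The kernel (1.1) thus multiplies a positive amplitude by
$$\prod_i(\cosh l_i-\cos\vartheta_i)>0.$$
Laplace's method gives each maximum a positive multiple of $X^{N/2-(N+r-h)/2}e^{\operatorname{Vol}(M(s))X/\pi}$. Adding these contributions finishes the proof. ∎

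### 6.2. Proof of Corollary 1.4

Denote the series by $\mathcal I$. We compute
$$a_n=\int_{-1/2}^{1/2}\mathcal I(\tau)\,q^{-n}\,d(\operatorname{Re}\tau)$$
on the circle $|q|=e^{-\epsilon}$, with $\epsilon=\sqrt{W/n}$. The *major arcs* are the arc $\frac\pi8\le\arg X\le\frac{3\pi}8$ and its mirror image.

**Step 1: The minor arcs.** We claim that $\limsup\epsilon\log|\mathcal I|\le0.82\,V$ off the major arcs. It suffices to consider a sequence along which $q$ converges to a point $\zeta$ of the unit circle.

By (2.3), $|\mathcal I|$ is at most $\kappa(q)^N$ times a polynomial in $1/\epsilon$. We have $\epsilon/|1-q^k|\le\frac1k+\epsilon$, and the left-hand side tends to $0$ unless $\zeta^k=1$. If $\zeta\ne1$, then (2.4) gives
$$\limsup\epsilon\log\kappa\le2\sum_{k\ge1}\frac1{(2k)^2}=\frac{\pi^2}{12}<0.82\,v_3.$$

If $\zeta=1$ and $\sin\arg X\to0$, the same argument gives the limit $0$. Otherwise $\operatorname{Im}X\to\infty$ along a subsequence, and the bound (3.3) applies. It holds for the filled series as well, by Step 1 of Section 6.1. Since $\epsilon=2\pi\operatorname{Im}X/|X|^2$, it gives the upper limit $V|\sin(2\arg X)|\le V/\sqrt2$.

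This proves the claim. As $W>0.82\,V$ for long slopes, the minor arcs contribute exponentially less than $e^{2\sqrt{Wn}}$.

**Step 2: The major arcs.** On the first major arc the integrand is
$$\bigl(c+O(X^{-1})\bigr)X^{\beta-2}e^{f(X)}\,dX,\qquad f(X)=\frac{WX}\pi+\frac{2\pi in}X.$$
The arc passes through the critical point $X_0=\pi e^{\pi i/4}\sqrt{2n/W}$, at which $\operatorname{Re}f$ has its unique maximum along the arc. We have
$$f(X_0)=2(1+i)\sqrt{Wn},\qquad f''(X_0)=\frac{2W}{\pi X_0}.$$
The arc therefore contributes
$$\frac{i\pi c}{\sqrt W}\,X_0^{\beta-3/2}\,e^{f(X_0)}\bigl(1+O(n^{-1/2})\bigr).$$
The mirror arc contributes the complex conjugate, and the sum is the stated formula. ∎

## 7. Questions and expectations

The regularity of the tetrahedra enters our proofs through Lemma 3.2 and the bound $\operatorname{Vol}\le V$ in Section 3.2. Together they show that no part of the integration domain outweighs the hyperbolic structure. For other triangulations the integrand can be larger elsewhere, and one has to prove that those regions cancel.

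**Question 7.1.** Do the analogues of Theorems 1.1 and 1.2 hold for every cusped hyperbolic 3-manifold?

For a slope which is not even, the domain $\Omega$ of Section 6.1 passes through the complete structure of $M$. Its volume exceeds that of the filling, so its contribution would have to cancel.

**Question 7.2.** Does this cancellation always occur, so that Theorem 1.3 holds for all long slopes? Does it then have a modular refinement like Theorem 1.2?
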